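\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[mathscr]{eucal}

\theoremstyle{plain}
\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{TheoremB}{Theorem B}
\newtheorem*{TheoremC}{Theorem C}
\newtheorem*{SimThm}{Simulation Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\corank}{corank}
\DeclareMathOperator{\Char}{Char}
\newcommand\Z{\mathbf Z}
\newcommand\A{\mathscr A}
\newcommand\FS{\mathcal{FS}}
\newcommand\Sph{\mathcal S}
\newcommand\Cyc{\mathcal Z}
\newcommand\Bas{\mathcal B}
\newcommand\eps{\varepsilon}
\newcommand\gen[1]{\langle #1\rangle}
\newcommand\ST{\emph{Simulation Theorem}}

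\title{Stable Translation Lengths in Free Splitting Complexes:\\
Undecidability and the Simulation Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\tau_\phi$ be the stable translation length of $\phi\in\Out(F_n)$ on the free splitting complex. We prove that, in each sufficiently large rank $n$, no algorithm decides whether $\tau_\phi=2$, or whether $\phi$ preserves a bi-infinite geodesic. The denominators of rational translation lengths are not bounded by any recursive function of word length. Undecidability also holds for the graph of splittings over trivial or maximal cyclic subgroups, and for every relative free splitting complex of large corank. The main tool is the \ST. It converts a machine $M$ into an explicit automorphism with $\tau_\phi=2-2/T$, where $T\le\infty$ is the shortest halting time of~$M$.
\end{abstract}

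\section{Introduction}

\noindent\textbf{Exact values of stable translation lengths.}
An automorphism $f$ of a connected graph $\mathcal X$ has stable translation length
$$\tau(f;\mathcal X)=\lim_{m\to\infty}\frac{d(x,f^mx)}{m}=\inf_{m\ge1}\frac{d(x,f^mx)}{m},$$
where $x$ is any vertex. For a hyperbolic group acting on a Cayley graph, these numbers are rational with a common denominator \cite{Gromov,Delzant}. Bowditch proved the same for a mapping class group acting on the curve graph, by showing that a fixed power of every pseudo-Anosov element preserves a geodesic \cite{Bowditch}. Translation lengths on the curve graph can be computed exactly, by work of Shackleton \cite{Shackleton} and Webb \cite{Webb}, and Bell and Webb do this in polynomial time \cite{BellWebb}.

\medskip\noindent\textbf{Free splitting complexes.}
Handel and Mosher proved that the free splitting complex $\FS(F_n)$ is hyperbolic \cite{HM:hyp}, and that $\phi\in\Out(F_n)$ is loxodromic exactly when it has a filling attracting lamination \cite{HM:lox}. In \cite{HM:I,HM:II,HM:III} they extended both results to the complex $\FS(\Gamma;\A)$ of a group $\Gamma$ relative to a free factor system $\A$, and estimated $\tau_\phi=\tau(\phi;\FS(\Gamma;\A))$ for loxodromic $\phi$. Their Two Over All Theorem bounds $\tau_\phi$ above by a multiple of the logarithm of the expansion factor \cite{HM:II}, and their theory of filling paths bounds it away from zero \cite{HM:III}.

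Those estimates use quasigeodesics. In the introduction of \cite{HM:III}, Handel and Mosher ask whether Bowditch's exact theory has an analogue: does a fixed power of every loxodromic element preserve a geodesic? We show that the exact value of $\tau_\phi$ can encode the halting problem. The answer is therefore negative even if the power is allowed to be any recursive function of~$\phi$.

\paragraph{Theorems A, B and C.}
Distances in $\FS(\Gamma;\A)$ are measured in the $1$-skeleton, as in \cite{HM:II}. We write $\Cyc(F_n)$ for the graph of one-edge splittings over trivial or maximal cyclic subgroups. This is Horbez's version \cite{Horbez} of Mann's cyclic splitting graph \cite{Mann}; see Section~\ref{SecGraphs}.

\begin{TheoremA}
There is an integer $n_0$ such that for each $n\ge n_0$ there exist $\psi,\theta\in\Out(F_n)$ with the following properties. Each $\phi_k=\psi\theta^k$, $k\ge0$, has rational translation length $\tau_{\phi_k}\in(1,2]$ on $\FS(F_n)$, and the set
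$$\{k\ge0 \mid \tau_{\phi_k}=2\}$$
is not recursive. Also, $\tau(\phi_k;\Cyc(F_n))=\frac12\tau_{\phi_k}$ for all $k$.
\end{TheoremA}

\begin{TheoremB}
Fix $n\ge n_0$. For $\phi\in\Out(F_n)$ given by its values on a basis, and known to have a filling lamination, each of the following questions is undecidable:
\begin{enumerate}
\item Is $\tau_\phi=2$?
\item Is $\tau_\phi$ an integer?
\item Does $\phi$ preserve a bi-infinite geodesic in $\FS(F_n)$?
\end{enumerate}
Moreover, among those $\phi$ for which $\tau_\phi$ is rational, the denominator of $\tau_\phi$ is not bounded by any recursive function of the word length of~$\phi$.
\end{TheoremB}

\begin{TheoremC}
Let $\Gamma$ be any group and $\A$ any free factor system with $\corank(\A)\ge n_0$. There exist $\psi,\theta\in\Out(\Gamma;\A)$ such that each $\psi\theta^k$, $k\ge0$, has rational translation length in $(1,2]$ on $\FS(\Gamma;\A)$, and the set of $k$ for which this length equals~$2$ is not recursive.
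\end{TheoremC}

The contents of the remaining sections are as follows.

\medskip\noindent\textbf{Section~\ref{SecState}: Stating the \ST.}
A \emph{clock machine} is a nondeterministic finite automaton equipped with integer clocks that advance at different constant rates. It can remember, prescribe and forget differences between clocks. The \ST\ attaches to such a machine $M$ an automorphism with $\tau_\phi=2-2/T(M)$, where $T(M)$ is the least duration of a halting run.

\medskip\noindent\textbf{Section~\ref{SecAB}: Application to Theorems A and B.}
We encode Minsky's two-counter machines \cite{Minsky} as clock machines. The idea of multiplying a stored number by racing two clocks of different rates comes from the theory of hybrid automata \cite{Alur}. We give the encoding in full, because our machines differ in their details.

\medskip\noindent\textbf{Section~\ref{SecC}: Application to Theorem C.}
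We compare $\FS(\Gamma;\A)$ with two complexes associated to a free subgroup of~$\Gamma$.

\medskip\noindent\textbf{Section~\ref{SecProof}: Proving the \ST.}
The proof first forces efficient paths through a sequence of ``checkpoints''. This imitates the use of large subsurface projections to control exact distances in the curve graph \cite{MM2,IJK}, and the ordering of such projections by the Behrstock inequality \cite{Behrstock}. In place of annular projections we use a variant of the relative twisting of Clay and Pettet \cite{ClayPettet}, taken about a filling element in the sense of Kapovich and Lustig \cite{KL}. The main point is that a checkpoint here is an infinite set of splittings, and that compatibility of consecutive splittings transmits unbounded integer data from one checkpoint to the next.

\subparagraph{Remarks and questions.}
The constant $n_0$ depends on a choice of two-counter machine, and we have not tried to make it small. Our automorphisms fix a proper free factor, so they say nothing about fully irreducible elements or about the free factor complex. We do not determine whether $\tau_\phi$ is always rational, nor whether it can be computed exactly when $\phi$ is fully irreducible.

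\section{Stating the Simulation Theorem}
\label{SecState}

\subsection{Graphs of splittings}
\label{SecGraphs}

Let $F$ be a nonabelian free group of finite rank. A \emph{splitting} of $F$ is a minimal action without inversions on a simplicial tree, not a point, in which each edge stabilizer is trivial or maximal cyclic. It is \emph{free} if all edge stabilizers are trivial. Splittings are taken up to equivariant homeomorphism. A \emph{collapse} contracts each component of an invariant subforest to a point.

The vertices of $\Cyc(F)$ are the splittings with one orbit of edges. Distinct vertices $S,S'$ are adjacent if they have a \emph{common refinement}, meaning a splitting with two orbits of edges whose two one-edge collapses are $S$ and $S'$. Let $\Sph(F)$ be the full subgraph on the free splittings, also known as the sphere graph. For a free factor $A$, let $\Sph(F;A)$ be the full subgraph on the free splittings in which $A$ fixes a vertex. Thus
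$$\Sph(F;A)\subset\Sph(F)\subset\Cyc(F).$$
We let $\Aut(F)$ act on the left, so that the vertex stabilizers of $\Phi S$ are the $\Phi$-images of those of $S$. Passing to the right action used in \cite{HM:II} does not affect translation lengths.

For a group $\Gamma$ with free factor system $\A$, the vertices of $\FS(\Gamma;\A)$ are the free splittings of $\Gamma$ with finitely many edge orbits in which the subgroups representing $\A$ are elliptic. Two vertices are adjacent if one collapses to the other \cite[Section~2.2]{HM:II}. The graph $\Sph(\Gamma;\A)$ of one-edge splittings is defined as above.

\begin{lemma}\label{LemDouble}
The distance between two one-edge splittings in $\FS(\Gamma;\A)$ is twice their distance in $\Sph(\Gamma;\A)$. Hence $\tau_\phi=2\,\tau(\phi;\Sph(\Gamma;\A))$.
\end{lemma}

\begin{proof}
Inserting common refinements turns a path of length $m$ in $\Sph(\Gamma;\A)$ into one of length $2m$ in $\FS(\Gamma;\A)$. Conversely, a composition of collapses is a collapse. So a geodesic in $\FS(\Gamma;\A)$ between one-edge splittings has the form $S_0,U_1,S_1,\dots,U_m,S_m$, where $U_i$ collapses to $S_{i-1}$ and $S_i$. After replacing each $S_i$ by one of its one-edge collapses, $S_{i-1}$ and $S_i$ are equal or adjacent in $\Sph(\Gamma;\A)$.
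\end{proof}

\subsection{Clock machines}

\begin{definition}[Clock machines]\label{DefMachine}
A \emph{clock machine} $M$ consists of the following data.
\begin{enumerate}
\item A finite directed graph whose vertices are called \emph{states}. It has a \emph{start} state $s$ with no incoming arrows, and a \emph{halt} state $h\ne s$ with no outgoing arrows.
\item A finite set $I$ of \emph{clocks}, with \emph{rates} $r_i\in\Z$ for $i\in I$.
\item For each state $q\ne h$, a finite list $E_q$ of equations $Z_i-Z_j=m$ in unknowns $(Z_i)_{i\in I}$, where $i\neq j$ and $m\in\Z$. We call $m$ the \emph{constant} of the equation.
\item For each state $q$, a family $\Pi_q$ of disjoint nonempty subsets of $I$, called the \emph{clusters} of $q$. The states $s$ and $h$ have no clusters.
\end{enumerate}
For $q\ne h$, join two clocks if they lie in one cluster of $q$ or occur together in an equation of $E_q$. The components of the resulting graph on $I$ are the \emph{blocks} of $q$. We require that for every arrow $q\to q'$, each cluster of $q'$ is a block of $q$.
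\end{definition}

\begin{definition}[Moves and runs]
A \emph{configuration} is a pair $(q,z)$, with $q$ a state and $z\in\Z^I$. For $q\ne h$, let $E(q,z)$ consist of $E_q$ together with the equations
$$Z_i-Z_j=z_i-z_j+r_i-r_j\qquad(i\ne j\text{ in a common cluster of }q).$$
There is a \emph{move} $(q,z)\to(q',z')$ if $q\to q'$ is an arrow and $z'$ satisfies every equation of $E(q,z)$ whose clocks lie in a cluster of $q'$.

A \emph{run} of \emph{duration} $T$ is a sequence of $T$ configurations joined by moves, beginning in state $s$ and ending in state $h$. Let $T(M)$ be the least duration of a run, with $T(M)=\infty$ if there is none.
\end{definition}

Thus the machine remembers only the differences between clocks in a common cluster. An equation joining two clusters merges them. An equation inside a cluster is a test, which must be passed if the next state keeps that cluster. Since the equations $E(q,z)$ connect each block of $q$, the remembered differences are determined by the sequence of states. In particular one can decide whether $M$ has a run of a given duration.

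\begin{example}[A timer]\label{ExTimer}
Take arrows $s\to q_1\to q_2\to q_3\to h$ and a loop at $q_1$. Take two clocks with rates $1,0$, forming a cluster of each $q_i$. Let $E_s$ be $Z_1-Z_2=0$ and let $E_{q_2}$ be $Z_1-Z_2=k$, where $k\ge2$; there are no other equations. If the $l$-th configuration of a run has state $q_i$, then $z_1-z_2=l-2$ there. So $q_3$ can only be entered when $l=k+2$, and $T(M)=k+3$.
\end{example}

\subsection{Statement of the theorem}

\begin{SimThm}
For each clock machine $M$ there is an integer $\nu$, independent of the constants in its equations, with the following property. Let $F=A*B$, where $A$ is free of finite rank at least $2$ and $B$ is free of rank $\nu$. Then there exists $\Phi\in\Aut(F)$, equal to the identity on $A$, such that:
\begin{enumerate}
\item\label{ItemLength} With the convention $1/\infty=0$,
$$\tau(\Phi;\Sph(F;A))=\tau(\Phi;\Sph(F))=\tau(\Phi;\Cyc(F))=1-\frac1{T(M)}.$$
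\item\label{ItemLine} Some vertex $S_*\in\Sph(F;A)$ is adjacent to $\Phi S_*$.
\item\label{ItemFamily} Mark some of the equations of $M$, and let $M_k$ be obtained by adding $k$ to their constants. There exists $\Theta\in\Aut(F)$, equal to the identity on $A$, such that (\ref{ItemLength}) and (\ref{ItemLine}) hold for $M_k$ and $\Phi\Theta^k$, for every $k\in\Z$.
\end{enumerate}
\end{SimThm}

For instance, Example~\ref{ExTimer} and Lemma~\ref{LemDouble} give all of the translation lengths $2-2/T$, $T\ge5$, in a single rank. So in large rank the set of translation lengths is not discrete.

\section{Application to Theorems A and B}
\label{SecAB}

\begin{proposition}\label{PropHalting}
There is a clock machine $M$ with marked equations such that $T(M_k)\ge3$ for all $k$, and the set $\{k\ge0\mid T(M_k)=\infty\}$ is not recursive.
\end{proposition}

We prove this in Sections~\ref{SecAffine} and~\ref{SecClocks}, and apply it in Section~\ref{SecProofAB}.

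\subsection{From counters to affine relations}
\label{SecAffine}

A \emph{two-counter machine} has two counters with values in the nonnegative integers, and finitely many instructions. An instruction halts; or increments a counter and passes to another instruction; or tests a counter, passing to one instruction if it is zero and otherwise decrementing it and passing to another. By Minsky's theorem \cite[Section 14.1]{Minsky}, we can fix such a machine for which the set of $c$ such that it halts from counter values $(c,0)$ is not recursive.

Encode counter values $(c,c')$ by the integer $25\cdot2^c3^{c'}$. We build a finite directed graph $D$ in which each edge $e$ carries a relation
$$\alpha_e\,n'=\gamma_e\,n+\beta_e\qquad(\alpha_e,\beta_e,\gamma_e\in\Z)$$
between an old value $n$ and a new value $n'$. There is a vertex for each instruction, the halting instruction being the \emph{terminal} vertex. For an instruction acting on the counter encoded by $p\in\{2,3\}$, we add edges as follows.
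\begin{itemize}
\item An increment is an edge with relation $n'=pn$.
\item The nonzero branch of a test is an edge with relation $pn'=n$.
\item The zero branch consists of one two-edge path for each $0<b<p$, each through its own new vertex, with relations $pn'=n-b$ and then $n'=pn+b$.
\end{itemize}
Finally, add an \emph{input edge} with relation $n'=k$, from a new vertex to the first instruction.

A \emph{complete path} is a directed path $e_1\cdots e_m$ that begins with the input edge and ends at the terminal vertex. It is \emph{solvable} if there are integers $n_0,\dots,n_m\ge3$ with
\begin{equation}\label{EqAffine}
\alpha_{e_l}n_l=\gamma_{e_l}n_{l-1}+\beta_{e_l}\qquad(1\le l\le m).
\end{equation}
Suppose $k=25\cdot2^c$. Integrality forces the path and the values $n_1,n_2,\dots$ to follow the computation from $(c,0)$, and all of these values exceed $3$. So a solvable complete path exists if and only if that computation halts.

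\subsection{From affine relations to clocks}
\label{SecClocks}

We build a clock machine that guesses a complete path and spends $n_l$ units of time in its $l$-th phase. For each pair consisting of an edge $e$ of $D$ and a residue modulo $3$, take three clocks, numbered $1,2,3$, with rates $\gamma_e,\ 0,\ \alpha_e+\gamma_e$.

Given a complete path, let $e_l$ be a blank symbol for $l\notin[1,m]$. For $1\le l\le m$, let $\Delta_l$ be the triple of clocks belonging to $(e_l,\,l\bmod3)$, and let $\Delta'_l$ consist of its clocks $1$ and $2$. Three consecutive triples are pairwise disjoint. For $0\le l\le m+1$ define the \emph{window}
$$\omega_l=(l\bmod 3,\ e_{l-1},\ e_l,\ e_{l+1}).$$
As the complete path varies, only finitely many windows occur. For each window take the three states in the following table, omitting entries that refer to a blank.
\begin{center}
\begin{tabular}{l|l|l}
State & Clusters & Equations\\ \hline
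$(\omega_l,\text{set})$ & $\Delta_{l-1},\ \Delta'_l$ & $Z_3-Z_1=\beta_{e_{l-1}}$ in $\Delta_{l-1}$\\
 & & $Z_3-Z_2=0$ in $\Delta_l$\\
 & & $Z_1-Z_2=0$ in $\Delta_{l+1}$\\
$(\omega_l,\text{check})$ & $\Delta_{l-1},\ \Delta_l,\ \Delta'_{l+1}$ & none\\
$(\omega_l,\text{wait})$ & $\Delta_l,\ \Delta'_{l+1}$ & none
\end{tabular}
\end{center}
Within each window put arrows $\text{set}\to\text{check}\to\text{wait}$ and a loop at wait. For every complete path also include the arrows
$$s\to(\omega_0,\text{set}),\qquad(\omega_l,\text{wait})\to(\omega_{l+1},\text{set})\ \ (0\le l\le m),\qquad(\omega_{m+1},\text{wait})\to h.$$
The table shows that each cluster at the head of an arrow is a block at its tail. The integer $k$ occurs only as the constant $\beta_e$ of the input edge. So, marking the equations in which it occurs, we have a family $M_k$ as in the \ST. Clearly $T(M_k)\ge3$.

Windows joined by an arrow overlap in two edge entries. Hence a directed path of states from $s$ to $h$ reads the windows $\omega_0,\dots,\omega_{m+1}$ of some complete path. It contains $n_l$ states with window $\omega_l$, where the $n_l\ge3$ are arbitrary.

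Consider one triple $\Delta_l$. Its first two equations can always be satisfied. They give $z_1-z_2=0$ at $(\omega_{l-1},\text{check})$ and $z_3-z_2=0$ at $(\omega_l,\text{check})$. At $(\omega_{l+1},\text{check})$ we must then have
$$z_1-z_2=\gamma_{e_l}(n_{l-1}+n_l),\qquad z_3-z_2=(\alpha_{e_l}+\gamma_{e_l})n_l .$$
The third equation, $z_3-z_1=\beta_{e_l}$, is therefore exactly \eqref{EqAffine}. So $M_k$ has a run if and only if there is a solvable complete path. Together with Section~\ref{SecAffine}, this proves Proposition~\ref{PropHalting}. \qed

\subsection{Proofs of Theorems A and B}
\label{SecProofAB}

\begin{proof}[Proof of Theorem A]
Apply the \ST\ to the machine of Proposition~\ref{PropHalting}, with $n_0=\nu+2$ and with $A$ of rank $n-\nu$. Let $\psi,\theta$ be the outer classes of $\Phi,\Theta$. By Lemma~\ref{LemDouble},
$$\tau_{\phi_k}=2\,\tau(\phi_k;\Cyc(F_n))=2-\frac2{T(M_k)} .$$
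This is a rational number in $(1,2]$, equal to $2$ exactly when $T(M_k)=\infty$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Each $\phi_k$ is loxodromic, so it has a filling lamination \cite{HM:lox}. If $T(M_k)<\infty$ then $1<\tau_{\phi_k}<2$. In that case $\phi_k$ preserves no bi-infinite geodesic, since it would translate such a geodesic by an integer. If $T(M_k)=\infty$, join $S_*$ to $\phi_kS_*$ by a path of length $2$ in $\FS(F_n)$. Its translates form an invariant line, which is geodesic because $d(S_*,\phi_k^mS_*)\ge m\tau_{\phi_k}=2m$. So each of the three questions about $\phi_k$ is equivalent to asking whether $T(M_k)=\infty$.

When $T(M_k)$ is finite, the denominator of $\tau_{\phi_k}$ is at least $T(M_k)/2$. The word length of $\phi_k$ is at most linear in $k$. A recursive bound on denominators would thus give a recursive bound on the finite values of $T(M_k)$. We could then decide whether $T(M_k)=\infty$ by checking finitely many durations.
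\end{proof}

\section{Application to Theorem C}
\label{SecC}

Write $\A=\{[G_1],\dots,[G_r]\}$ and
$$\Gamma=\underbrace{G_1*\cdots*G_r*A_0}_{\widetilde A}*\,B,$$
where $B$ is free of rank $\nu=n_0-2$ and $A_0$ is free of finite rank at least $2$. Choose nontrivial $b\in A_0$ and $g_i\in G_i$, and put
$$A=\gen{A_0,\ g_1bg_1^{-1},\dots,g_rbg_r^{-1}}.$$
The group $A$ is free, since it lies in the normal closure of $A_0$ in $\widetilde A$, which is a free product of conjugates of $A_0$. Let $F=A*B\le\Gamma$, so that $\Gamma=\widetilde A*_AF$. Take $\Phi,\Theta\in\Aut(F)$ as in Section~\ref{SecProofAB}. They fix $A$ pointwise, so they extend to automorphisms of $\Gamma$ fixing $\widetilde A$ pointwise. Let $\psi,\theta\in\Out(\Gamma;\A)$ be the classes of these extensions.

We define maps of vertex sets
$$\FS(F;\{[A]\})\longrightarrow\FS(\Gamma;\A)\longrightarrow\FS(F).$$
For the first, let $V$ be the stabilizer of the unique vertex fixed by $A$, and replace $V$ by $\widetilde A*_AV$ in the quotient graph of groups.

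The second passes to the minimal $F$-invariant subtree. To see that it is defined, suppose $F$ fixes a vertex $v$ in a free splitting of $\Gamma$ relative to $\A$. A nontrivial element fixes at most one vertex. Both $b$ and $g_ibg_i^{-1}$ fix $v$, so $g_iv=v$. Hence $v$ is the vertex fixed by $G_i$. Then all of $\Gamma$ fixes $v$, a contradiction.

Both maps respect collapses, so neither increases distance, and both commute with $\Phi$ and $\Theta$. The translation length of $\Phi\Theta^k$ on each of the two outer complexes is $2-2/T(M_k)$, by the \ST\ and Lemma~\ref{LemDouble}. It therefore has the same value on $\FS(\Gamma;\A)$. Proposition~\ref{PropHalting} completes the proof. \qed

\section{Proving the Simulation Theorem}
\label{SecProof}

\paragraph{A sketch.}
We construct $\Phi$ together with a free factor $H$. The $j$-th \emph{checkpoint} is the set of splittings in which $\Phi^j(H)$ is elliptic. A large twist built into $\Phi$ obliges an efficient path to visit the checkpoints in order, which ordinarily takes one step for each. Some splittings lie in two consecutive checkpoints, and visiting one of them saves a step.

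The splitting at which a step is saved encodes both the halt state and the start state of $M$. If the path then wastes no step, each subsequent splitting must encode a configuration reached by $M$. A wasted step may erase this information, but it also cancels the saving. So a net saving requires a run of $M$, and the best possible rate of saving is $1/T(M)$.

The information is stored in words $xa^mx'^{-1}$ lying in a vertex group. If free splittings are pictured as spheres in a connected sum of copies of $S^1\times S^2$, such a word corresponds to a tube that joins two sheets of the sphere and runs $m$ times around the loop $a$. The next sphere has sheets across both ends of that tube. To be disjoint from the first sphere it must have a tube of its own, surrounding the old one. Lemma~\ref{LemTransport} is the algebraic form of this observation, and the proof uses only that form.

\subsection{Three lemmas about trees}

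For a splitting $S$ and $g\in F$, let $\ell_S(g)$ be the translation length of $g$ on the tree $S$. Let $\Char(g)$ be its axis if $\ell_S(g)>0$, and its fixed subtree otherwise. If $\Char(g)$ and $\Char(g')$ are disjoint, at distance $D$, then $\ell_S(gg')=\ell_S(g)+\ell_S(g')+2D$ \cite{CullerMorgan}. A noncyclic subgroup fixes at most one vertex of $S$. Recall also that maximal cyclic subgroups of $F$ are malnormal.

\begin{lemma}[Filling elements]\label{LemFill}
Let $G\le F$ be a nonabelian subgroup with a given finite basis. There exist $w\in G$, not a power of a basis element, and $\kappa\ge1$, such that for every $S\in\Cyc(F)$:
\begin{enumerate}
\item if $\ell_S(w)=0$ then $G$ fixes a vertex of $S$;
\item $\ell_S(g)\le\kappa\,\ell_S(w)$ for each $g\in G$ of word length at most $4$.
\end{enumerate}
We call such a $w$ a \emph{filling element} of $G$.
\end{lemma}

\begin{proof}
An action on an $\mathbf R$-tree is \emph{very small} if arc stabilizers are trivial or maximal cyclic and tripod stabilizers are trivial. By \cite[Corollary~1.6]{KL}, some $w\in G$ has positive translation length in every nontrivial minimal very small action of $G$. Such a $w$ is not a power of a basis element. The projectivized length functions of these actions form a compact space \cite{CullerMorgan,CohenLustig}. So for each $g\in G$ the ratio $\ell(g)/\ell(w)$ is bounded over all of them.

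Now let $S\in\Cyc(F)$. If a nontrivial element fixes edges $e$ and $fe$, malnormality puts $f$ in the stabilizer of $e$. So it fixes at most one edge. Hence $G$ either fixes a vertex of $S$ or has a very small action on its minimal subtree. Both conclusions follow.
\end{proof}

\begin{lemma}[Overlaps]\label{LemOverlap}
Let $S$ be a splitting, let $\ell_S(w)>0$, and suppose that $g$ does not commute with $w$. The nearest point projection of $\Char(g)$ to the axis of $w$ has length at most $\ell_S(g)+2\ell_S(w)$.
\end{lemma}

\begin{proof}
Otherwise $\Char(g)$ meets the axis in a longer segment. After inverting $g$ if necessary, $g$ fixes this segment or translates along it in the same direction as $w$. Then $u=g^{-1}w^{-1}gw\neq1$ fixes a subsegment of length greater than $\ell_S(w)$. So $u$ and $wuw^{-1}$ fix a common edge, and hence commute. By malnormality $w$ commutes with $u$, and therefore with $g^{-1}w^{-1}g$. By malnormality again, $g$ commutes with $w$.
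\end{proof}

\begin{lemma}[Transport]\label{LemTransport}
Let $S,S'\in\Cyc(F)$ be adjacent. Let $V,V'$ be the stabilizers of vertices $v\in S$ and $v'\in S'$, and assume that $V\cap V'$ is not cyclic. If
$$x,x'\in V',\qquad x\notin V,\qquad g\in V,\qquad xgx'\in V,$$
then $g\in V'$.
\end{lemma}

\begin{proof}
In a common refinement, color an edge red if it survives in $S$ and blue if it survives in $S'$. The preimage of $v$ is a blue subtree and the preimage of $v'$ is a red subtree. They have a common point $p$, since otherwise $V\cap V'$ would fix the arc joining them. The segment $[p,fp]$ is blue for $f\in V$ and red for $f\in V'$.

The three segments
$$[x^{-1}p,\,p],\qquad[p,\,gp],\qquad[gp,\,gx'p]$$
are red, blue and red. The first is nondegenerate, because $x\notin V$. If $gp\ne p$, their concatenation has no backtracking, so $[x^{-1}p,gx'p]$ contains a red edge. But this segment is a translate of $[p,xgx'p]$, which is blue. Hence $gp=p$, and so $g\in V'$.
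\end{proof}

\subsection{The automorphism}
\label{SecAut}

Fix a clock machine $M$, a basis of $A$, and an element $a$ of that basis. Throughout, $\eps$ ranges over $\{1,2\}$. Introduce the letters
$$X=\{x_{i,\eps}\mid i\in I,\ \eps=1,2\}\ \cup\ \{t_q\mid q\text{ a state}\}\ \cup\ \{y\},$$
and a set of further letters $\widehat X=\{\hat x\mid x\in X-\{t_s\}\}$. Extend $x\mapsto\hat x$ to an isomorphism $A*\gen{X-\{t_s\}}\to A*\gen{\widehat X}$ that is the identity on $A$. The \emph{words of the equation} $Z_i-Z_j=m$ are
$$\rho_\eps(i,j,m)=x_{i,\eps}\,a^m\,x_{j,\eps}^{-1}.$$

For each nonempty $J\subset I$ choose $i(J)\in J$, and write $x_{J,\eps}=x_{i(J),\eps}$. For $q\ne h$ and a block $J$ of $q$, let $P(q,J)$ be the set of states $p$ such that $q\to p$ is an arrow and $J\in\Pi_p$. This set contains neither $s$ nor $h$. Choose a filling element $u_{q,J}$ of the free group $A*\gen{t_p\mid p\in P(q,J)}$.

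\paragraph{Obligations.} For each $q\ne h$, let $O_q$ be the following list of elements of $A*\gen{X-\{t_s\}}$:
\begin{description}
\item[(O1)] $y$, and $t_p$ for each state $p\ne s$ such that there is no arrow $q\to p$;
\item[(O2)] the words of the equations in $E_q$;
\item[(O3)] $x_{J,\eps}^{-1}\,u_{q,J}$ for each block $J$ of $q$ and each $\eps$.
\end{description}
Let $C$ consist of one new letter $c_{q,o}$ for each $q\neq h$ and each entry $o$ of $O_q$. Identify $B$ with the free group on $X\cup\widehat X\cup C$; this defines $\nu$. These letters and the basis of $A$ form the \emph{standard basis} of $F$. Put
$$H=A*\gen{\widehat X\cup C}.$$
Choose a filling element $w$ of $H$, with constant $\kappa$, and an integer $N>2K+2$, where $K=2\kappa+2$.

\paragraph{Definition of $\Phi$.} Let $\Phi$ be the identity on $A$, and set
\begin{align*}
\Phi(x)&=\hat x\quad(x\in X-\{t_s\}), & \Phi(t_s)&=t_h,\\
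\Phi(\hat t_q)&=t_q\quad(q\ne s,h), & \Phi(\hat t_h)&=t_s,\\
\Phi(\hat x_{i,\eps})&=x_{i,\eps}\,a^{-r_i}\,\hat x_{i,\eps}^{-1}, & \Phi(\hat y)&=w^Ny,\\
\Phi(c_{q,o})&=c_{q,o}^{-1}\,t_q\,\hat o .
\end{align*}
Note that $t_q\in\Phi(H)$ for all $q\ne h$. The definitions give two identities:
\begin{align}
c_{q,o}&=t_q\cdot\Phi(o)\cdot\Phi(c_{q,o})^{-1},\label{EqC}\\
\rho_\eps(i,j,m)&=\Phi(\hat x_{i,\eps})\cdot\Phi\bigl(\rho_\eps(i,j,m+r_i-r_j)\bigr)\cdot\Phi(\hat x_{j,\eps})^{-1}.\label{EqRho}
\end{align}
In each of them the outer factors lie in $\Phi(H)$ and the middle factor lies in $H$.

Let $V_s$ be generated by all standard basis elements except $t_s$, and $V_h$ by all except $t_h$. The group $\Phi(V_s)$ is generated by $\widehat X$ and $\Phi(H)$, so it lies in $V_h$. It contains $A$, $\widehat X$, the $t_q$ with $q\ne h$, and the $x_{i,\eps}$. It therefore contains $C$, hence $w$, hence $y$. So $\Phi(V_s)=V_h$. Since $\Phi(t_s)=t_h$, the map $\Phi$ is onto, and so it is an automorphism. We have also shown that
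\begin{equation}\label{EqJoin}
\gen{H,\Phi(H)}=V_h,\qquad\gen{\Phi^{-1}(H),H}=V_s .
\end{equation}

A decomposition $F=V*\gen t$ determines a one-edge free splitting $S(V,t)$, the tree of the HNN extension with vertex group $V$ and stable letter $t$. If $t$ belongs to a basis whose other elements generate $V$, we say that $S(V,t)$ is \emph{dual to $t$} in that basis. Splittings dual to two elements of one basis are adjacent, being distinct collapses of the Cayley tree.

Put $S_*=S(V_s,t_s)$. Then $\Phi S_*=S(V_h,t_h)$, which proves conclusion~(\ref{ItemLine}) of the theorem.

For conclusion~(\ref{ItemFamily}), changing the constants of $M$ changes none of $F,H,w,N$ or the $u_{q,J}$. For each word $o=\rho_\eps(i,j,m)$ of a marked equation in $E_q$, define
$$\Theta(c_{q,o})=c_{q,o}\,x_{j,\eps}\,a\,x_{j,\eps}^{-1},$$
and let $\Theta$ fix all other standard basis elements. Then
$$\Phi\Theta^k(c_{q,o})=c_{q,o}^{-1}\,t_q\,\hat x_{i,\eps}\,a^{m+k}\,\hat x_{j,\eps}^{-1},$$
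so $\Phi\Theta^k$ is the automorphism that this construction assigns to $M_k$. It remains to prove conclusion~(\ref{ItemLength}).

\subsection{Outline of the computation in 3 steps}

For $S\in\Cyc(F)$ and $j\in\Z$ put $\lambda_j(S)=\ell_S(\Phi^j(w))$, so that $\lambda_j(\Phi S)=\lambda_{j-1}(S)$. By Lemma~\ref{LemFill}, $\lambda_j(S)=0$ exactly when $\Phi^j(H)$ fixes a vertex of $S$. That vertex is then the unique one fixed by $A$, so it does not depend on $j$.

\begin{definition}[Shortcuts]
A \emph{shortcut} is a path $R_1,\dots,R_L$ in $\Cyc(F)$ such that
$$\lambda_l(R_l)=0\ \ (1\le l\le L),\qquad\lambda_0(R_1)=0,\qquad\lambda_{L+1}(R_L)=0.$$
Let $L_0\le\infty$ be the least number of vertices in a shortcut.
\end{definition}

\begin{description}
\item[Step 1: Only shortcuts save time.] $\tau(\Phi;\Cyc(F))\ge1-1/L_0$.
\item[Step 2: Shortcuts give runs.] $L_0\ge T(M)$.
\item[Step 3: Runs give short paths.] $\tau(\Phi;\Sph(F;A))\le1-1/T(M)$.
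\end{description}
Since $\Sph(F;A)\subset\Sph(F)\subset\Cyc(F)$, these three inequalities prove conclusion~(\ref{ItemLength}).

\subsection{Step 1: Only shortcuts save time}

Say that $S\in\Cyc(F)$ is
\begin{itemize}
\item \emph{before} $j$, if $\lambda_j(S)>0$ and $\lambda_{j-1}(S)\le\lambda_j(S)$;
\item \emph{after} $j$, if $\lambda_j(S)>0$ and $\lambda_{j+1}(S)\le\lambda_j(S)$;
\item \emph{at} $j$, if it is neither before nor after $j$.
\end{itemize}

\begin{lemma}[Checkpoints]\label{LemCheck}
Every path in $\Cyc(F)$ of length at most $2$, from a vertex before $j$ to a vertex after $j$, contains a vertex at which $\lambda_j=0$.
\end{lemma}

\begin{proof}
We may assume $j=0$. Let $b=yay^{-1}$. Neither $a$ nor $b$ commutes with $w$, since they are primitive and $w$ is not a power of either. Consider any splitting $S$ in which $w$ is hyperbolic, and parametrize its axis so that $w$ acts by $+1$. For $g$ not commuting with $w$, let $\pi_S(g)$ be the largest point of the projection of $\Char(g)$ to this axis. It exists by Lemma~\ref{LemOverlap}. Define the twisting number
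$$\operatorname{tw}(S)=\pi_S(b)-\pi_S(a).$$

Suppose that $U$ collapses to $S$. The collapse takes each $\Char(g)$ onto $\Char(g)$, commutes with projection to the axis of $w$, and is monotone and $w$-equivariant along that axis. So it takes $\pi_U(g)$ to $\pi_S(g)$. Thus if $m\le\operatorname{tw}(U)\le m+1$ with $m\in\Z$, the same inequalities hold for $\operatorname{tw}(S)$. Applying this to a common refinement, $\operatorname{tw}$ changes by at most $1$ between adjacent vertices of $\Cyc(F)$ at which $\lambda_0>0$.

Suppose that $S$ is before $0$. The elements $\Phi(a)=a$, $\Phi(b)=\hat ya\hat y^{-1}$ and $\Phi(ab)$ have word length at most $4$ in $H$. By Lemma~\ref{LemFill} applied to $\Phi S$,
$$\ell_S(a),\ \ell_S(b),\ \ell_S(ab)\ \le\ \kappa\lambda_{-1}(S)\ \le\ \kappa\,\ell_S(w).$$
In units of $\ell_S(w)$, the sets $\Char(a)$ and $\Char(b)$ are therefore within distance $\kappa$ of each other. Each projects to a segment of length at most $\kappa+2$, by Lemma~\ref{LemOverlap}. Hence $|\operatorname{tw}(S)|\le K$.

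If $S$ is after $0$, apply the same argument to $a$ and $w^Nbw^{-N}=\Phi(\hat ya\hat y^{-1})$, using $\lambda_1$ in place of $\lambda_{-1}$. Since $\pi_S(w^Nbw^{-N})=\pi_S(b)+N$, we get $|\operatorname{tw}(S)+N|\le K$.

A path violating the lemma would give $N\le2K+2$, contrary to the choice of $N$.
\end{proof}

In particular, no vertex is both before and after $j$, and a vertex before $j$ is not adjacent to one after $j$. If $S$ is before $j$ then $\lambda_{j+1}(S)>\lambda_j(S)$, so $S$ is before $j+1$. Likewise, if $S$ is after $j$ then it is after $j-1$. Directly from the definitions,
\begin{equation}\label{EqAt}
S\text{ is at }j\text{ and at }j+1\quad\Longrightarrow\quad\lambda_j(S)=\lambda_{j+1}(S)=0 .
\end{equation}

Three consecutive groups $\Phi^j(H)$ generate $F$, by \eqref{EqJoin}, so three consecutive $\lambda_j$ never vanish together. Since $\lambda_{-1}(S_*)=\lambda_0(S_*)=0$, the vertex $S_*$ is before $1$ and after $-2$.

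Fix $m\ge1$ and a geodesic $P_0,\dots,P_D$ in $\Cyc(F)$ from $S_*$ to $\Phi^{m+3}S_*$. For $1\le j\le m+1$, the vertex $P_0$ is before $j$ and $P_D$ is after $j$. Define $k_j$ so that $P_{k_j-1}$ is the last vertex before $j$, and put $R_j=P_{k_j}$. Then $R_j$ is at $j$, and $\delta_j=k_{j+1}-k_j\ge0$ for $1\le j\le m$. We have:
\begin{description}
\item[(a)] If $\delta_j=0$, then $\lambda_j$ and $\lambda_{j+1}$ both vanish at $R_j=R_{j+1}$.
\item[(b)] If $\delta_j=1$, then either $\lambda_j(R_j)=0$, or $\lambda_j$ and $\lambda_{j+1}$ both vanish at $R_{j+1}$.
\end{description}
Statement (a) is \eqref{EqAt}. For (b), the vertex $R_{j+1}$ is not before $j$. If it is after $j$, apply Lemma~\ref{LemCheck} to $P_{k_j-1},R_j,R_{j+1}$. If it is at $j$, apply \eqref{EqAt}.

\begin{description}
\item[Claim:] If $j<j'$, if $\delta_j=\delta_{j'}=0$, and if $\delta_l=1$ for $j<l<j'$, then $j'-j\ge L_0$.
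\end{description}
Let $i$ be the largest index with $j<i\le j'$ such that $\lambda_{i-1}(R_i)=\lambda_i(R_i)=0$; by (a), the index $j+1$ has this property. By (b) and maximality of $i$, we have $\lambda_l(R_l)=0$ for $i\le l<j'$. By (a), $\lambda_{j'}$ and $\lambda_{j'+1}$ vanish at $R_{j'}$. So $\Phi^{1-i}$ takes $R_i,\dots,R_{j'}$ to a shortcut with at most $j'-j$ vertices. This proves the claim.

Suppose that exactly $e$ of the numbers $\delta_1,\dots,\delta_m$ are zero. By the claim, all but at most $m/L_0$ of the gaps between consecutive zeros contain an index with $\delta_l\ge2$. Therefore
$$D\ \ge\ \sum_{j=1}^m\delta_j\ \ge\ m-e+\Bigl(e-1-\frac m{L_0}\Bigr)\ =\ m\Bigl(1-\frac1{L_0}\Bigr)-1 .$$
Dividing by $m+3$ and letting $m\to\infty$ completes Step 1.

\subsection{Step 2: Shortcuts give runs}

Let $V$ be a vertex stabilizer that contains $H$, in some splitting in $\Cyc(F)$. Say that $V$ \emph{carries} the configuration $(q,z)$ if $t_q\notin V$ and if, for each cluster $J$ of $q$,
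$$x_{i,\eps}\notin V\quad\text{and}\quad\rho_\eps(i,j,z_i-z_j)\in V\qquad(i,j\in J,\ \eps=1,2).$$
One group may carry several configurations, or none.

\begin{lemma}\label{LemMove}
Let $S,S'\in\Cyc(F)$ be adjacent, with vertex stabilizers $V$ and $\Phi(W)$, where $H\le V$ and $H\le W$. Suppose that $V$ carries $(q,z)$, that $q\ne h$, and that $t_s\in W$. Then there is a move $(q,z)\to(q',z')$ such that $W$ carries $(q',z')$.
\end{lemma}

\begin{proof}
The intersection $V\cap\Phi(W)$ contains $A$, so Lemma~\ref{LemTransport} is available. Apply it to \eqref{EqC}, using $c_{q,o}\in V$ and $t_q\notin V$. It gives $o\in W$ for every $o\in O_q$. Next let $i,j$ lie in a cluster of $q$. Since $x_{i,\eps}\notin V$ and $H\le V$, we have $\Phi(\hat x_{i,\eps})\notin V$. So the lemma also applies to \eqref{EqRho} with $m=z_i-z_j$. Altogether,
\begin{equation}\label{EqOblig}
W\text{ contains }O_q\text{ and the words of all equations in }E(q,z).
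\end{equation}

The group $W$ is the stabilizer of a vertex $v$ of $\Phi^{-1}S'$, and $v$ is the only vertex fixed by $A$. Fix a block $J$ of $q$. For each $i\in J$ and each $\eps$,
\begin{equation}\label{EqBlock}
x_{i,\eps}\in W\iff x_{J,\eps}\in W\iff u_{q,J}\in W\iff t_p\in W\text{ for all }p\in P(q,J).
\end{equation}
The first equivalence holds because the equations $E(q,z)$ connect $J$, the second by (O3), and the third because $u_{q,J}$ is filling.

If $W$ contained every $t_p$, then \eqref{EqBlock} and (O1) would give $W=F$, which is impossible. Choose $q'$ with $t_{q'}\notin W$. By hypothesis $q'\ne s$, so $q\to q'$ is an arrow by (O1).

Let $J$ be a cluster of $q'$. It is a block of $q$, and $q'\in P(q,J)$. So \eqref{EqBlock} gives $u_{q,J}\notin W$ and $x_{i,\eps}\notin W$ for all $i\in J$. Choose equations of $E(q,z)$ that form a spanning tree on $J$, and choose integers $z'_i$, $i\in J$, that satisfy them. By \eqref{EqOblig}, for each $\eps$ the elements $x_{i,\eps}a^{z'_i}$, $i\in J$, lie in a single right coset of $W$. That is, $\rho_\eps(i,j,z'_i-z'_j)\in W$ for all $i,j\in J$.

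It remains to check that $z'$ satisfies any other equation $Z_i-Z_j=m$ of $E(q,z)$ with $i,j\in J$. Put $\mu=m-z'_i+z'_j$. Then
$$(x_{i,\eps}a^{z'_i})\,a^\mu\,(x_{j,\eps}a^{z'_j})^{-1}\in W,\qquad\text{and hence}\qquad f_\eps=x_{J,\eps}\,a^\mu\,x_{J,\eps}^{-1}\in W .$$
Each $f_\eps$ fixes $v$ and $x_{J,\eps}v$. By (O3), $x_{J,1}v=x_{J,2}v=u_{q,J}v\ne v$. So $f_1$ and $f_2$ fix a common edge, and therefore commute. Since $a,x_{J,1},x_{J,2}$ are distinct basis elements, this forces $\mu=0$.

Do this for each cluster of $q'$, and choose the remaining coordinates of $z'$ arbitrarily.
\end{proof}

Now let $R_1,\dots,R_L$ be a shortcut, and let $W_l$ be the stabilizer of the vertex of $\Phi^{-l}R_l$ fixed by $H$. By \eqref{EqJoin}, $V_s\le W_1$ and $V_h\le W_L$. As $W_1\ne F$, we have $t_s\notin W_1$. Let $l_0$ be the last index with $t_s\notin W_{l_0}$. Then $W_{l_0}$ carries $(s,0)$.

Starting at $l=l_0$, apply Lemma~\ref{LemMove} to the pairs $\Phi^{-l}R_l,\ \Phi^{-l}R_{l+1}$, with $V=W_l$ and $W=W_{l+1}$. This produces a sequence of moves, continuing until the state is $h$ or the index is $L$. Any configuration carried by $W_L$ has state $h$, because $V_h\le W_L$. In either case we obtain a run of duration at most $L$. This completes Step 2.

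\subsection{Step 3: Runs give short paths}

If $T(M)=\infty$, the required inequality holds because $S_*$ is adjacent to $\Phi S_*$. Otherwise fix a run $(q_1,z^1),\dots,(q_T,z^T)$ with $T=T(M)$.

For each $l$, form a basis $\Bas_l$ from the standard basis as follows. For each cluster $J$ of $q_l$ and each $\eps$, replace the letters $x_{i,\eps}$, $i\in J$, by
$$\text{the \emph{link} }\ x_{J,\eps}^{-1}\,u_{q_{l-1},J}\qquad\text{and the \emph{tubes} }\ \rho_\eps\bigl(i,\,i(J),\,z^l_i-z^l_{i(J)}\bigr),\quad i\in J-\{i(J)\}.$$
Let $W_l=\gen{\Bas_l-\{t_{q_l}\}}$ and $S_l=S(W_l,t_{q_l})\in\Sph(F;A)$. Since $s$ and $h$ have no clusters, $S_1=S_*$ and $S_T=\Phi S_*$.

\begin{lemma}\label{LemAdjacent}
For $1\le l<T$, the splittings $S_l$ and $\Phi S_{l+1}$ are adjacent.
\end{lemma}

\begin{proof}
Write $q=q_l$ and $q'=q_{l+1}$, so that $q\ne h$ and $q'\ne s$. We first check that
\begin{equation}\label{EqOblig2}
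W_{l+1}\text{ contains }O_q\text{ and the words of all equations in }E(q,z^l).
\end{equation}
This is clear for (O1). Every other element in question belongs to some block $J$ of $q$. If $J$ is a cluster of $q'$, then its elements (O3) are links of $\Bas_{l+1}$. Its equations are satisfied by $z^{l+1}$, so their words lie in the group generated by the tubes. If $J$ is not a cluster of $q'$, then it is disjoint from all clusters of $q'$, so each $x_{i,\eps}$ with $i\in J$ belongs to $\Bas_{l+1}$. In this case $u_{q,J}\in W_{l+1}$ as well, because $q'\notin P(q,J)$. This proves \eqref{EqOblig2}.

Put $V'=\Phi(W_{l+1})$, which contains $\Phi(H)$. Modify $\Bas_l$ by the following three operations, in order. Each replaces $\Bas_l-\{t_q\}$ by another basis of $W_l$ and leaves $t_q$ alone.
\begin{enumerate}
\item Replace $y$ by $\Phi(\hat y)$, each remaining letter $x_{i,\eps}$ by $\Phi(\hat x_{i,\eps})$, and each link $x_{J,\eps}^{-1}u$ by $\Phi(\hat x_{J,\eps})^{-1}u$. Each replacement multiplies a basis element by an element of $H$. All the new elements lie in $\Phi(H)$; for links, this uses that $u$ does not involve $t_h$.
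\item For each $p\ne q,h$, replace each $c_{p,o}$ by $\Phi(c_{p,o})=c_{p,o}^{-1}t_p\hat o\in\Phi(H)$.
\item The set $\Bas_{l+1}-(\widehat X\cup C\cup\{t_s\})$ is a basis of $A*\gen{X-\{t_s\}}$. Replace the standard basis of $A*\gen{\widehat X}$ by its $\Phi$-image. One of the new elements is $\Phi(t_{q'})$, and all the others lie in $V'$.
\end{enumerate}
The elements not yet considered also lie in $V'$. The letters $t_p$ with $p\ne h$ lie in $\Phi(H)$, and $t_h=\Phi(t_s)\in V'$ because $q'\ne s$. The letters $c_{q,o}$ lie in $V'$ by \eqref{EqC} and \eqref{EqOblig2}. The tubes of $\Bas_l$ lie in $V'$ by \eqref{EqRho} and \eqref{EqOblig2}.

We have found a basis of $F$ in which $S_l$ is dual to $t_q$, and in which every element except $\Phi(t_{q'})$ lies in $V'$. Those elements generate $V'$, as one sees by applying the retraction $F=V'*\gen{\Phi(t_{q'})}\to V'$. So $\Phi S_{l+1}=S(V',\Phi(t_{q'}))$ is dual to a second element of the same basis.
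\end{proof}

By Lemma~\ref{LemAdjacent},
$$S_*=S_1,\quad\Phi S_2,\quad\Phi^2S_3,\quad\dots,\quad\Phi^{T-1}S_T=\Phi^TS_*$$
is a path of length $T-1$ in $\Sph(F;A)$. Hence $\tau(\Phi;\Sph(F;A))\le(T-1)/T$. This completes Step~3 and the proof of the \ST. \qed

\end{document}
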